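\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{fact}[mthm]{Fact}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title[Optimal destabilizers of surfaces]{Optimal destabilizers of log canonical surfaces with negative average scalar curvature}
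\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta;L)$ be a polarized log canonical surface with $(K_X+\Delta)\cdot L>0$ that is not uniformly K-stable. We prove that its stability threshold is an algebraic number, computed either by finitely many divisorial valuations or by a component of $\lfloor\Delta\rfloor$. This gives a non-uniform criterion for uniform K-stability. It also gives a Yau--Tian--Donaldson correspondence with test objects of finite type for smooth surfaces with $K_X\cdot L>0$ and discrete polarized automorphism group, including rational and ruled surfaces. The proof is algebraic and rests on a decomposition of the non-Archimedean Mabuchi functional into intersection numbers on birational models of $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Yau--Tian--Donaldson conjecture relates constant scalar curvature K\"ahler (cscK) metrics to K-stability. After the work of Boucksom--Jonsson \cite{BJ3} and Darvas--Zhang \cite{DZ}, its uniform version was proved by Trusiani.

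\begin{fact}[{\cite[Theorem A]{Tr}}]\label{ytd}
Let $(X,L)$ be a smooth polarized variety such that $\operatorname{Aut}^\circ(X,L)$ consists of scalars. Then $c_1(L)$ contains a cscK metric if and only if $(X,L)$ is uniformly K-stable.
\end{fact}

Uniform K-stability of a polarized pair $(X,\Delta;L)$ is the positivity of the \emph{stability threshold}
\[
\sigma=\inf M^\NA/J^\NA,
\]
where the infimum runs over all nontrivial test configurations. One would like its failure to be witnessed by a single object described by finitely many data. For log Fano pairs this is the theorem of Liu--Xu--Zhuang \cite{LXZ}. For toric surfaces it is Donaldson's theorem on simple piecewise linear functions \cite{Do}. For smooth surfaces in the controlled cone, which lies in the region $K_X\cdot L<0$, it is due to Zhang--Zhou \cite{ZZ} and Li--Wang \cite{LW}. For a general smooth variety, \cite{BJ3} gives a destabilizing non-Archimedean metric of finite energy, but no finite description of it.

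Two examples show what a general statement has to allow. Hattori \cite[\S7]{Hat} constructed log canonical (lc) surface pairs that are K-stable but not uniformly K-stable. There the infimum is approached by degenerations that shrink to a boundary curve. On the other hand, Tian and Zhang \cite{TZ} showed that a fivefold proposed by J. Liu has an optimal degeneration with an irrational polarization. They suggest allowing irrational parameters in the definition of stability.

We show that shrinking to a boundary curve and irrational parameters are the only two phenomena that can separate K-stability from uniform K-stability on an lc surface with $(K_X+\Delta)\cdot L>0$. Put
\[
H=K_X+\Delta,\qquad V=L^2,\qquad c=\frac{2H\cdot L}{V}.
\]
A \emph{chain} on a resolution $Y\to X$ is a finite sum $N(t)=\sum\nu_E(t)E$, $0\le t\le b$, such that $P(t)=L-N(t)$ is nef and each $\nu_E$ is a nonnegative, convex, piecewise linear function with $\nu_E(0)=0$. Slopes and breakpoints are arbitrary real numbers. The conditions $\ord_E(s)\ge k\nu_E(\lambda/k)$ and $\lambda\le kb$ define a filtration of the spaces $H^0(X,kL)$, cut out by finitely many divisorial valuations. We set
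\begin{align*}
M(N)&=\frac1V\int_0^b\Bigl(2\Bigl(H+\sum_{\nu_E(t)>0}A(E)E\Bigr)\cdot P(t)-cP(t)^2\Bigr)dt,\\
J(N)&=\frac1V\int_0^b\bigl(V-P(t)^2\bigr)dt,
\end{align*}
where $A$ is the log discrepancy. For a component $C$ of $\lfloor\Delta\rfloor$ we set
\[
\sigma_C=c-\frac{H\cdot C}{L\cdot C}.
\]
Our main result is the following.

\begin{mthm}[Theorem \ref{main}, Theorem \ref{alg}]\label{A}
Let $(X,\Delta;L)$ be a polarized lc surface with $\sigma\le0$ and $\sigma<c$. Then either $\sigma=M(N)/J(N)$ for a nontrivial chain $N$, or $\sigma=\sigma_C$ for a component $C$ of $\lfloor\Delta\rfloor$. Moreover, $\sigma$ is an algebraic number.
\end{mthm}

If $c>0$, the hypothesis says only that the pair is not uniformly K-stable.

\begin{mcor}[Corollary \ref{crit}]\label{B}
A polarized lc surface with $(K_X+\Delta)\cdot L>0$ is uniformly K-stable if and only if
\begin{itemize}
\item[(a)] $M(N)>0$ for every nontrivial chain $N$, and
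\item[(b)] $\dfrac{(K_X+\Delta)\cdot C}{L\cdot C}<\dfrac{2(K_X+\Delta)\cdot L}{L^2}$ for every component $C$ of $\lfloor\Delta\rfloor$.
\end{itemize}
\end{mcor}

Condition (b) is the inequality that Sz\'ekelyhidi \cite{Sz} and Auvray \cite{Au} found for metrics with cusp singularities. It is vacuous for klt pairs and for normal surfaces without boundary. Hattori's pairs satisfy (a) but not (b); see Example \ref{hex}. Corollary \ref{slc} extends the criterion to semi-log canonical surfaces. In the smooth case, Fact \ref{ytd} gives the following.

\begin{mcor}[Corollary \ref{csck}]\label{C}
Let $(X,L)$ be a smooth polarized surface with $K_X\cdot L>0$ such that $\operatorname{Aut}^\circ(X,L)$ consists of scalars. Then $c_1(L)$ contains a cscK metric if and only if $M(N)>0$ for every nontrivial chain $N$.
\end{mcor}

We assume no positivity of $K_X+\Delta$ beyond its degree. In particular, $X$ may be rational or ruled and may contain infinitely many negative curves. The curves in a minimizing sequence may then move in families, and their degrees may become unbounded as $P(t)^2\to0$. This is the main difficulty. Chains may have irrational slopes as well as irrational breakpoints, so they are more general than the real-polarized test configurations of \cite{TZ}. We do not claim that rational chains suffice, and we do not treat polystability.

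The starting point of the proof holds in every dimension, with the definitions of \S\ref{sdec}.

\begin{mthm}[Theorem \ref{dec}]\label{D}
Up to translation, every normal ample test configuration comes from a rational semiample chain $N$, and every such chain defines one. In this correspondence, $M^\NA=M(N)$ and $J^\NA=J(N)$.
\end{mthm}

For the energy terms, this is a form of the decomposition formula of Hattori \cite[\S5]{Hat}, which extends work of Ross--Thomas \cite{RT}. Chains are algebraic versions of the test curves of Ross--Witt Nystr\"om \cite{RWN}, and Xia \cite{Xia} expressed the entropy through test curves on smooth varieties. Finite sets of divisorial valuations were introduced as test objects in \cite{BJ2}, with a uniform inequality. We give a direct proof of Theorem \ref{D} for pairs, but the new point of this paper is the attainment in Theorem \ref{A}.

\subsection*{Outline of this paper}
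In \S\ref{snot} we fix notation, and in \S\ref{sdec} we prove Theorem \ref{D}. In \S\ref{sineq} we show that the entropy controls the degree of the support of a chain. In \S\ref{sone} we pass from a minimizing sequence to a convex path on a single resolution. In \S\ref{spl} we make such a path piecewise linear. In \S\ref{smain} we deduce the main results.

\section{Notations}\label{snot}

We work over $\C$. A \emph{polarized lc pair} $(X,\Delta;L)$ consists of a normal projective variety $X$ of dimension $n$, an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is lc, and an ample $\Q$-line bundle $L$. We write
\[
H=K_X+\Delta,\qquad V=L^n,\qquad c=nH\cdot L^{n-1}/V,
\]
and denote the log discrepancy by $A=A_{(X,\Delta)}\ge0$. The average scalar curvature is $-c$.

A \emph{model} is a birational morphism $Y\to X$ with $Y$ smooth and projective. We omit pullbacks of $L$ and $H$ from the notation, write $\Exc$ for the reduced exceptional divisor, and define $\Delta_Y$ by $K_Y+\Delta_Y=H$. Prime divisors on $X$ are identified with their strict transforms. A model is \emph{adapted} to a finite set of its prime divisors if their union with $\Exc$ and $\Supp\Delta$ has simple normal crossings (snc).

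Let $(\cX,\cL)$ be a normal ample test configuration over $\operatorname{Spec}\C[\tau]$, with compactification $(\overline\cX,\overline\cL)$. For a component $S$ of $\cX_0$, put $b_S=\ord_S(\tau)$ and $v_S=b_S^{-1}\ord_S|_{\C(X)}$. By \cite[\S7]{BHJ},
\begin{equation}\label{MJ}
\begin{aligned}
V M^\NA&=\sum_Sb_SA(v_S)\,\cL^n\cdot S+H\cdot\overline\cL^{\,n}-\frac{c}{n+1}\overline\cL^{\,n+1},\\
VJ^\NA&=L^n\cdot\overline\cL-\frac1{n+1}\overline\cL^{\,n+1}.
\end{aligned}
\end{equation}
By the projection formula, these numbers may be computed on any normal projective variety mapping birationally to both $\overline\cX$ and $X\times\mathbb P^1$. They are invariant under translations $\cL\mapsto\cL+a\cX_0$. We put $\sigma=\inf M^\NA/J^\NA$, over the test configurations with $J^\NA>0$. The pair is \emph{K-semistable} if $\sigma\ge0$ and \emph{uniformly K-stable} if $\sigma>0$.

Suppose that $r\cL$ is generated by sections $s_i\tau^{-\lambda_i}$ with $s_i\in H^0(X,rL)$. Put $t_i=\lambda_i/r$ and $D_i=\operatorname{div}(s_i)/r$. The $D_i$ have no common point. The function
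\begin{equation}\label{FS}
\varphi(v)=\max_i\bigl(t_i-v(D_i)\bigr)
\end{equation}
on divisorial valuations is independent of these choices and determines $(\cX,\cL)$; see \cite[\S2]{BJ1}.

A piecewise linear (PL) function is always continuous and has finitely many pieces.

\section{Chains and the Decomposition Formula}\label{sdec}

\begin{de}
An effective $\R$-divisor $N$ on a model is \emph{admissible} if $P=L-N$ is nef. We then put
\[
G(N)=\sum_{E\subset\Supp N}A(E)E,\qquad d(N)=V-P^n,
\]
\[
m(N)=n\bigl(H+G(N)\bigr)\cdot P^{n-1}-cP^n.
\]
The numbers $d(N)$ and $m(N)$ do not change under pullback to a higher model.
\end{de}

\begin{de}
A \emph{chain} is a family $N(t)=\sum\nu_E(t)E$, $t\in[0,b]$, of admissible divisors on a fixed model, where $E$ runs over a fixed finite set, each $\nu_E$ is convex and PL, and $N(0)=0$. The $\nu_E$ are then nondecreasing. We put $N(t)=0$ for $t<0$, and
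\[
M(N)=\frac1V\int_0^bm(N(t))\,dt,\qquad J(N)=\frac1V\int_0^bd(N(t))\,dt.
\]
A chain is \emph{nontrivial} if $N(b)\ne0$. It is \emph{rational} if $b$ and all affine pieces of the $\nu_E$ are rational. A rational chain is \emph{semiample} if $P(t)=L-N(t)$ is semiample for all rational $t$.
\end{de}

\begin{thm}\label{dec}
A rational semiample chain $N$ defines a normal ample test configuration with $M^\NA=M(N)$ and $J^\NA=J(N)$. Up to translation, every nontrivial normal ample test configuration arises in this way.
\end{thm}

\begin{proof}
We may assume that $N(b)$ has snc support on $Y$. Consider the graded $\cO_Y[\tau]$-algebra with pieces
\[
\mathcal R_k=\bigoplus_{\lambda\in\mathbb Z,\ \lambda\le kb}\cO_Y\bigl(-\lceil kN(\lambda/k)\rceil\bigr)\tau^{-\lambda}\qquad(k\ge1).
\]
In local coordinates for the snc divisor, it is the pullback under a smooth morphism of the semigroup algebra of the cone over the rational polyhedron
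\[
\{((x_E),t):\ t\le b,\ x_E\ge\nu_E(t)\}.
\]
Hence it is finitely generated and normal. Let $\cY\to Y\times\mathbb A^1$ be its relative Proj, and let $\cL=L+\cO(1)$. The vertices of the polyhedron lie over rational values of $t$, where $P(t)$ is semiample. Thus $\cL$ is semiample over $\mathbb A^1$. Its ample model is a normal ample test configuration of $(X,L)$, whose function \eqref{FS} is
\begin{equation}\label{leg}
\varphi(v)=\max_{0\le t\le b}\bigl(t-v(N(t))\bigr).
\end{equation}

We compute \eqref{MJ} on $\overline\cY$. For a $\Q$-line bundle $D$ on $X$ and sufficiently large and divisible $k$, pushing forward to $Y$ gives
\[
\chi\bigl(\overline\cY,k(\overline\cL+D)\bigr)=\sum_{\lambda=0}^{kb}\chi\bigl(Y,k(L+D)-\lceil kN(\lambda/k)\rceil\bigr).
\]
By Riemann--Roch, $(\overline\cL+D)^{n+1}=(n+1)\int_0^b(P(t)+D)^ndt$. Taking for $D$ the multiples of $H$ and of $L$, we get
\[
\frac{\overline\cL^{\,n+1}}{n+1}=\int_0^bP^n\,dt,\qquad H\cdot\overline\cL^{\,n}=n\int_0^bH\cdot P^{n-1}dt,\qquad L^n\cdot\overline\cL=bV.
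\]

The components of $\cY_0$ are read off from the facets of the polyhedron. The facet $t=b$ gives the trivial valuation. There is one further component $S$ for each $E$ and each maximal interval $I$ on which $\nu_E$ is affine with positive slope. Write this slope as $p/q$ in lowest terms. Then $b_S=p$ and $v_S=(q/p)\ord_E$. For divisible $k$, the degree $k$ part of the homogeneous coordinate sheaf of $S$ is
\[
\bigoplus_{\lambda\in kI\cap q\mathbb Z}\cO_Y\bigl(-\lceil kN(\lambda/k)\rceil\bigr)|_E.
\]
Riemann--Roch on $E$ gives $\cL^n\cdot S=\frac nq\int_IE\cdot P^{n-1}dt$. Therefore
\[
b_SA(v_S)\,\cL^n\cdot S=nA(E)\int_IE\cdot P^{n-1}dt.
\]
For fixed $E$, these intervals cover $\{\nu_E>0\}$ and no more, up to an endpoint. Summing over $S$ proves the first assertion.

Conversely, let $\varphi$ be as in \eqref{FS}. After a translation, $\min t_i=0$; put $b=\max t_i$. For a valuation $v$ and $t\in[0,b]$, set
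\[
\nu_v(t)=\min\Bigl\{\sum\theta_iv(D_i):\ \theta_i\ge0,\ \sum\theta_i=1,\ \sum\theta_it_i\ge t\Bigr\}.
\]
This function is convex and PL, and $\max_t(t-\nu_v(t))=\varphi(v)$. Since the $D_i$ have no common point, $\nu_v(0)=0$. Choose a model $Y$ on which each of the finitely many divisors
\[
D_i-D_j,\qquad (t_l-t_j)D_i+(t_i-t_l)D_j+(t_j-t_i)D_l
\]
has disjoint positive and negative parts. The signs of $v$ on these divisors determine the combinatorial type of the lower convex hull of the points $(t_i,v(D_i))$, and hence an optimal vertex $\theta$ for each $t$. Near a point $y\in Y$, each of these divisors is effective or anti-effective. Thus, for fixed $t$, a single vertex $\theta$ is optimal for all $v$ whose centre contains $y$.

Put $N(t)=\sum_{E\subset Y}\nu_{\ord_E}(t)E$. Then $\sum\theta_iD_i-N(t)$ is effective and misses $y$. It follows that $v(N(t))=\nu_v(t)$ for all $v$, and that $P(t)$ is semiample for rational $t$. So $N$ is a rational semiample chain, and \eqref{leg} is the given function.
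\end{proof}

\emph{From now on, $n=2$.} We use two simple facts about an admissible divisor $N$. First,
\begin{equation}\label{exc}
E\cdot P=0\quad\text{for every exceptional curve }E\not\subset\Supp N,
\end{equation}
because $0\le E\cdot P=-E\cdot N\le0$. Second,
\begin{equation}\label{dN}
d(N)=L\cdot N+P\cdot N\ge L\cdot N\ge0.
\end{equation}
If $d(N)=0$, then $N$ is exceptional and $N^2=0$, so $N=0$. In particular, $J>0$ on nontrivial chains. Along a chain, $d(N(t))$ is nondecreasing.

\begin{prop}\label{real}
We have $\sigma=\inf M(N)/J(N)$ over all nontrivial chains. The infimum is unchanged if we use only rational semiample chains such that $\nu_C(t)>0$ for all $t>0$ and all $C\subset\lfloor\Delta\rfloor$.
\end{prop}

\begin{proof}
By Theorem \ref{dec}, it suffices to approximate $M$ and $J$ of an arbitrary chain $N$ by those of chains of the second kind. We may rescale $t$ so that $b=1$. Choose an effective $\Q$-divisor $F$ with support $\Exc\cup\lfloor\Delta\rfloor$ such that $L-F$ is ample. Put
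\[
N_\epsilon(t)=(1-\epsilon)N(t)+\epsilon tF.
\]
Then $L-N_\epsilon(t)$ is ample for $t>0$. Every curve added to the support has $A(E)=0$ or $E\cdot P(t)=0$, by \eqref{exc}. Hence $M(N_\epsilon)\to M(N)$ and $J(N_\epsilon)\to J(N)$.

Next replace $N_\epsilon$ by its linear interpolation at the points $i/k$. The support changes only for $t$ in a set of measure $O(1/k)$, so $M$ and $J$ converge as $k\to\infty$. Finally, convexity and the vanishing of prescribed values are rational linear conditions on the numbers $\nu_E(i/k)$. We can therefore perturb these numbers to rational ones, preserving convexity, supports and ampleness.
\end{proof}

\begin{prop}\label{curve}
We have $\sigma\le\sigma_C$ for every component $C$ of $\lfloor\Delta\rfloor$.
\end{prop}

\begin{proof}
Let $C^*$ be the numerical pullback of $C$ to a model. It is effective and orthogonal to the exceptional curves. Choose an effective exceptional $F$ with $L-F$ ample. For small $t$, the class $L-F-tC^*$ is ample, so $L-tC^*$ is positive on all nonexceptional curves. Thus $N(t)=tC^*$ is a chain on $[0,b]$ for small $b$. We have $G(N(t))\cdot P(t)=0$, and hence
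\[
d(N(t))=2t\,L\cdot C+O(t^2),\qquad m(N(t))=c\,d(N(t))-2t\,H\cdot C.
\]
Let $b\to0$ and apply Proposition \ref{real}.
\end{proof}

\section{Inequalities on Surfaces}\label{sineq}

Fix $r$ such that $rL$ is Cartier, and $C_1>0$ such that $C_1L\pm H$ are nef. By \eqref{dN},
\begin{equation}\label{HN}
|H\cdot N|\le C_1d(N).
\end{equation}
Since $m(N)=2G(N)\cdot P-2H\cdot N+c\,d(N)$, the threshold $\sigma$ is finite. Put $\gamma=c-\sigma$ and $\mu(N)=m(N)-\sigma d(N)$. With $G=G(N)$, we have
\begin{equation}\label{mu}
\mu(N)=2G\cdot P-2H\cdot N+\gamma d(N)=2(H+G)\cdot P-\gamma P^2-\sigma V.
\end{equation}

We use the minimal model program and the cone theorem for lc surfaces \cite{Fu}. In particular, each negative extremal ray contains a curve of log canonical degree at least $-4$. So $H+4rL$ is nef. Put $C_0=(H+4rL)\cdot L$.

\begin{lem}\label{deg}
Let $N$ be admissible and put $\theta=1-\sqrt{d(N)/V}$. Then
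\[
G\cdot P\ge\theta\,G\cdot L-(1-\theta)C_0.
\]
Consequently, if $\gamma>0$ and $C_2=2C_0+2C_1V$, then
\begin{equation}\label{degb}
\mu(N)\ge\frac{P^2}{V}\,G\cdot L-C_2.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $Y$ is adapted to $\Supp N$. Define $B$ by
\[
K_Y+B=H+\sum_{E\subset\Exc\cup\Supp N}A(E)E.
\]
It is an snc divisor with coefficients in $[0,1]$. By \eqref{exc}, $K_Y+B$ and $H+G$ have the same intersection number with $P$, and likewise with $L$.

Run a $(K_Y+B)$-minimal model program over $X$, and let $g:(Y,B)\to(Y_1,B_1)$ be the result. No $(K_{Y_1}+B_1)$-negative curve is contracted to a point of $X$, so $K_{Y_1}+B_1+4rL$ is nef by the cone theorem. Let $Q$ be its pullback to $Y$. Then $K_Y+B+4rL-Q$ is effective and exceptional over $X$.

Write $d=d(N)$. Since $V-d\le L\cdot P\le V$, we have
\[
(P-\theta L)^2\ge V(1-\theta)^2-d=0,\qquad(P-\theta L)\cdot L\ge\sqrt{dV}-d\ge0.
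\]
The Hodge index theorem gives $Q\cdot(P-\theta L)\ge0$. Therefore
\[
C_0+G\cdot P\ge(H+4rL+G)\cdot P\ge Q\cdot P\ge\theta\,Q\cdot L=\theta(C_0+G\cdot L).
\]
The last assertion follows from \eqref{HN}, \eqref{mu} and $\theta\ge P^2/2V$.
\end{proof}

The next lemma shows that a minimizing sequence can shrink only towards a boundary curve.

\begin{lem}\label{small}
Suppose that $\gamma>0$ and that $\sigma<\sigma_C$ for all $C\subset\lfloor\Delta\rfloor$. Then there are $\delta>0$ and $\eta\in(0,V)$ such that $\mu(N)\ge\delta d(N)$ for every admissible $N$ with $d(N)\le\eta$.
\end{lem}

\begin{proof}
Choose $\delta\in(0,\gamma/2)$ such that $H\cdot C\le(\gamma-2\delta)L\cdot C$ for all $C\subset\lfloor\Delta\rfloor$. Let $a>0$ be a lower bound for the nonzero numbers $A(C)\,L\cdot C$, where $C$ runs over the curves on $X$. Write $d=d(N)$.

If $G\cdot L>0$, then $G\cdot L\ge a$. Lemma \ref{deg} and \eqref{HN} give $\mu(N)\ge2a-O(\sqrt d)$, uniformly in $N$. This is at least $\delta d$ when $\eta$ is small.

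If $G\cdot L=0$, then every nonexceptional component of $N$ lies in $\lfloor\Delta\rfloor$, so $H\cdot N\le(\gamma-2\delta)L\cdot N$. The Hodge index theorem gives $P^2\le(V-L\cdot N)^2/V$, and hence $d\ge(2-\eta/V)L\cdot N$. For small $\eta$ we get $2H\cdot N\le(\gamma-\delta)d$. Now use \eqref{mu}.
\end{proof}

The \emph{trace} on a model $Y$ of a divisor on another model is obtained by pulling back to a common higher model and pushing forward to $Y$.

\begin{lem}\label{trace}
Let $N'$ be admissible, let $N$ be its trace on $Y$, and put $P'=L-N'$, $P=L-N$. Then $N$ is admissible and $P^2\ge P'^2$. If $Y$ is adapted to a set $\Theta$ of components of $N$, and $G_\Theta=\sum_{E\in\Theta}A(E)E$, then
\[
\bigl(H+G(N')\bigr)\cdot P'\ge(H+G_\Theta)\cdot P.
\]
\end{lem}

\begin{proof}
We may assume that $N'$ lies on a model $Y'$ with a morphism $g:Y'\to Y$. On surfaces, the pushforward of a nef class is nef. By the negativity lemma, $g^*P-P'=N'-g^*N$ is effective. This gives the first assertion, and also $\Supp g^*G_\Theta\subset\Supp N'$.

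The divisor $\Delta_Y+G_\Theta$ has snc support and coefficients at most $1$. So $\ord_F(g^*G_\Theta)\le A(F)$ for every curve $F$ on $Y'$, and hence $g^*G_\Theta\le G(N')$. Intersect with $P'$ and use $H\cdot P'=H\cdot P$.
\end{proof}

\section{Reduction to a Single Model}\label{sone}

We need two preliminary lemmas. The first is a logarithmic variant of the classical arguments of Castelnuovo--de Franchis and Jouanolou \cite{Jo}.

\begin{lem}\label{pencil}
Suppose that $(X,\Delta)$ is defined over an algebraically closed field $k\subset\C$, and let $\cD$ be an infinite set of integral curves on $X_k$. Assume that $K_Y+\Exc+\sum_{C\in\cD'}C$ is not big whenever $\cD'\subset\cD$ is finite and $Y$ is a model over $k$ adapted to $\cD'$. Then there is a dominant rational map $X_k\dashrightarrow\mathbb P^1_k$ that contracts all but finitely many members of $\cD$.
\end{lem}

\begin{proof}
Let $\Omega$ be the vector space of rational $1$-forms that lie in $H^0(Y,\Omega^1_Y(\log(\Exc+\sum_{\cD'}C)))$ for some such $\cD'$ and $Y$. These forms are closed \cite[3.2.14]{De}. On a fixed model, finitely many members of $\cD$ span the numerical classes of all the others. By the residue sequence, a numerically trivial divisor with snc support is the residue of a logarithmic form. Hence all but finitely many $C\in\cD$ are poles of elements of $\Omega$.

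Choose $\omega_1,\dots,\omega_e\in\Omega$ that form a basis of the $k(X)$-span of $\Omega$; here $e=1$ or $2$. Let $K\subset k(X)$ be the field generated over $k$ by the coefficients of all elements of $\Omega$ in this basis. If $e=1$, every coefficient $f$ satisfies $df\wedge\omega_1=0$. If $e=2$, any finitely many coefficients are ratios of sections of a single divisor $K_Y+\Exc+\sum_{\cD'}C$, which is not big. In both cases $K$ has transcendence degree at most one.

For all but finitely many $C\in\cD$, the $\omega_i$ are regular along $C$ while some element of $\Omega$ is not. Then $\ord_C$ is nontrivial on $K$. Choose a nonconstant $f\in K$. Since $K$ is algebraic over $k(f)$, the valuation $\ord_C$ is nontrivial on $k(f)$. This means that $f$ contracts $C$.
\end{proof}

The second lemma is the generic limit construction of de Fernex--Musta\c t\u a \cite{dFM} and Koll\'ar \cite{Ko}, which was used for stability thresholds in \cite{BlJ}. Fix a countable algebraically closed field $k_0\subset\C$ over which $(X,\Delta;L)$ is defined.

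\begin{lem}\label{generic}
Let $D_{j,l}$ $(j,l\ge1)$ be reduced divisors on $X$ such that $L\cdot D_{j,l}$ is bounded in $j$ for each $l$. After passing to a subsequence in $j$, there exist
\begin{itemize}
\item a countable algebraically closed field $k$ with $k_0\subset k\subset\C$, and reduced divisors $D_l$ on $X_k$;
\item finitely generated $k_0$-algebras $R_1\subset R_2\subset\cdots$ with union $k$, and $k_0$-homomorphisms $\psi_j:R_j\to\C$;
\end{itemize}
such that, for each $l$ and all large $j$, the divisor $D_l$ is defined over $R_j$ and specializes to $D_{j,l}$ under $\psi_j$.
\end{lem}

\begin{proof}
The tuples $(D_{j,1},\dots,D_{j,l})$ are $\C$-points $z_{j,l}$ of a $k_0$-scheme $Z_l$ of finite type parametrizing tuples of reduced curves. There are only countably many closed subsets of the $Z_l$. After passing to a subsequence, each of them contains $z_{j,l}$ either for almost all $j$ or for finitely many $j$. The smallest closed subset of $Z_l$ of the first kind is irreducible. Let $\xi_l$ be its generic point. Then $\xi_{l+1}$ maps to $\xi_l$, and every constructible set containing $\xi_l$ contains almost all $z_{j,l}$.

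Let $k$ be the algebraic closure of the union of the residue fields of the $\xi_l$, embedded in $\C$ over $k_0$. The $\xi_l$ define the divisors $D_l$. For every sufficiently large finitely generated subalgebra $R\subset k$, we get a morphism $\operatorname{Spec}R\to Z_l$ whose image is constructible and contains $\xi_l$. So almost all $z_{j,l}$ lift to $\operatorname{Spec}R$. A diagonal subsequence finishes the proof.
\end{proof}

Any finite collection of models $Y$, morphisms between them, and curves $E$, all over $k$, specializes under $\psi_j$ for large $j$. We write $Y_j$ and $E_j$ for the results; $Y_j$ is again a model of $X$. For large $j$ this preserves integrality and distinctness of curves, snc conditions, ampleness, intersection numbers and log discrepancies. Indeed, each of these spreads out over a finitely generated subalgebra of $k$.

\begin{prop}\label{one}
Suppose that $\sigma\le0$, $\gamma>0$, and $\sigma<\sigma_C$ for all $C\subset\lfloor\Delta\rfloor$. Let $\eta$ be as in Lemma \ref{small}. Then there are $b\in(0,1]$ and admissible divisors $N(t)$, $t\in(-\infty,b)$, supported on a fixed finite set of curves of a fixed model, such that the coefficients of $N(t)$ are convex and nondecreasing, $N$ is not identically zero, and
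\[
d(N(0))\le\eta,\qquad\int_{-\infty}^b\mu(N(t))\,dt\le0.
\]
\end{prop}

\begin{proof}
\emph{Step 1: normalization.} Choose nontrivial chains $N_j$ with
\[
\int\mu(N_j)\,dt\le\epsilon_j\int d(N_j)\,dt,\qquad 0<\epsilon_j<\delta/2,\quad\epsilon_j\to0.
\]
By Lemma \ref{small}, $d(N_j)>\eta$ at the right endpoint. After an affine change of $t$, we may regard $N_j$ as defined on $(-\infty,1]$, with $d(N_j(0))=\eta$. Then $\mu(N_j)\ge\delta d(N_j)$ on $(-\infty,0]$, and $\mu(N_j)\ge-C_2$ on $[0,1]$. Hence
\[
\frac\delta2\int_{-\infty}^0d(N_j)\,dt\le C_2+\frac{\delta V}2.
\]
So the integrals of $d(N_j)$ are bounded, and
\begin{equation}\label{lims}
\limsup_j\int_{-\infty}^1\mu(N_j)\,dt\le0.
\end{equation}

Put $P_j=L-N_j$. For $t\in[0,1]$, the divisor $P_j(t)-(1-t)P_j(0)-tP_j(1)$ is effective. Therefore $P_j(t)^2\ge(1-t)^2(V-\eta)$. The function $G(N_j(t))\cdot L$ is nondecreasing. Integrating \eqref{degb} over $[t,1]$ shows that it is bounded in $j$ for each $t<1$.

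Let $D_{j,l}$ be the reduced divisor on $X$ formed by the nonexceptional components of $N_j(1-1/l)$. Outside $\lfloor\Delta\rfloor$, the log discrepancies of curves on $X$ are bounded away from zero. Thus $L\cdot D_{j,l}$ is bounded in $j$, and we apply Lemma \ref{generic}.

\emph{Step 2: the limit.} There are countably many prime divisors $E$ over $X_k$. For each of them, the functions $\ord_{E_j}N_j(t)$ are convex and nondecreasing. They are bounded independently of $j$, as one sees by intersecting the trace of $P_j(t)$ on $Y_j$ with the specialization of an ample class. After passing to a subsequence, the limits
\[
\nu_E(t)=\lim_j\ord_{E_j}N_j(t),\qquad w(t)=\lim_jP_j(t)^2
\]
exist for all $E$ and all $t<1$. Put $\underline\mu(t)=\liminf_j\mu(N_j(t))$. By \eqref{lims} and Fatou's lemma,
\[
\int_{-\infty}^1\underline\mu\,dt\le0.
\]

For a model $Y$ over $k$, put $N_Y(t)=\sum_{E\subset Y}\nu_E(t)E$ and $P_Y=L-N_Y$. If $t\le1-1/l$, the trace of $N_j(t)$ on $Y_j$ is supported on the specialization of $\Exc\cup D_l$. So $N_Y(t)$ is supported on $\Exc\cup D_l$, and its intersection numbers are the limits of those of the traces. By Lemma \ref{trace}, $N_Y(t)$ is admissible, $P_Y(t)^2\ge w(t)$, and
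\begin{equation}\label{low}
\underline\mu(t)\ge2(H+G_\Theta)\cdot P_Y(t)-\gamma w(t)-\sigma V
\end{equation}
whenever $Y$ is adapted to a set $\Theta$ of components of $N_Y(t)$.

Let $\cD(t)$ be the finite set of curves $C$ on $X_k$ with $\nu_C(t)>0$, and let $\cD=\bigcup_{t<1}\cD(t)$. By \eqref{degb},
\begin{equation}\label{low2}
\underline\mu(t)\ge\frac{w(t)}V\sum_{C\in\cD(t)}A(C)\,L\cdot C-C_2.
\end{equation}

\emph{Step 3: finitely many curves suffice.}
\begin{claim}
There are $b\in(0,1]$ with $\int_{-\infty}^b\underline\mu\,dt\le0$ and admissible divisors $N(t)$, $t<b$, supported on a fixed finite set and with convex nondecreasing coefficients, such that
\begin{equation}\label{cl}
P(t)^2\ge w(t),\qquad\mu(N(t))+\gamma\bigl(P(t)^2-w(t)\bigr)\le\underline\mu(t).
\end{equation}
\end{claim}

If $Y$ is adapted to a finite set $\cD'\subset\cD$, define $B$ by
\[
K_Y+B=H+\sum_{E\subset\Exc}A(E)E+\sum_{C\in\cD'}A(C)C.
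\]
Then $B\ge\Exc+\sum_{\cD'}C$. There are three cases.

\emph{Case 1: $\cD$ is finite.} Take $b=1$, a model $Y$ adapted to $\cD$, and $N=N_Y$. Then \eqref{cl} follows from \eqref{low} and \eqref{mu}.

\emph{Case 2: $\cD$ is infinite and $K_Y+B$ is big for some $\cD'$ and $Y$.} We show that $\underline\mu\ge0$ near $t=1$. The function $w$ is nonincreasing. If its limit at $1$ is positive, then $\underline\mu(t)\to\infty$ by \eqref{low2}. Suppose that $w(t)\to0$, and choose $\epsilon>0$ such that $K_Y+B-\epsilon L$ is big. For $t$ near $1$ we have $\cD'\subset\cD(t)$. By \eqref{exc}, \eqref{low} and $\sigma\le0$,
\[
\underline\mu(t)\ge2(K_Y+B)\cdot P_Y(t)-\gamma w(t)\ge2\epsilon\sqrt{Vw(t)}-\gamma w(t),
\]
which is nonnegative near $1$. Now choose $b\in(0,1)$ with $\underline\mu\ge0$ on $[b,1)$, and argue as in Case 1 on a model adapted to $\cD(b)$.

\emph{Case 3: $\cD$ is infinite and $K_Y+B$ is never big.} Resolve the map of Lemma \ref{pencil} and take its Stein factorization $f:Y\to T$. We may assume that $Y$ is adapted to the finitely many horizontal members of $\cD$. All but finitely many fibres are smooth, irreducible, and transverse to the resulting snc divisor. Let $\cD'$ consist of the members of $\cD$ that are not such fibres. It is finite. After blowing up inside the finitely many other fibres, $Y$ is adapted to every finite subset of $\cD$. Each $C\in\cD\setminus\cD'$ has $A(C)=1$ and is numerically a general fibre $F$.

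Let $B$ correspond to $\cD'$. By assumption, $K_Y+B+lF$ is not big for any $l\ge0$. Hence $(K_Y+B)\cdot F\le0$. Take $b=1$, and obtain $N(t)$ from $N_Y(t)$ by deleting the components in $\cD\setminus\cD'$. Then
\[
P(t)\equiv P_Y(t)+u(t)F,\qquad u(t)\ge0.
\]
So $P(t)$ is nef and $P(t)^2\ge w(t)$. Since
\[
\bigl(H+G(N(t))\bigr)\cdot F\le(K_Y+B)\cdot F\le0,
\]
inequality \eqref{low} with $\Theta=\Supp N(t)$ gives \eqref{cl}. The claim is proved.

By \eqref{cl}, we have $d(N(0))\le V-w(0)=\eta$ and $\int_{-\infty}^b\mu(N)\,dt\le0$. If $N$ were identically zero, \eqref{cl} would give
\[
\int_{-\infty}^b\underline\mu\,dt\ge\gamma\int_0^b(V-w)\,dt\ge\gamma b\eta>0,
\]
a contradiction.
\end{proof}

\section{Piecewise Linearization}\label{spl}

In this section we replace a convex path by a PL path with a bounded number of pieces, without increasing the integral of $\mu$. The intersection matrix of the support need not be negative definite. We use only that distinct curves meet nonnegatively, and we state the result abstractly so that curves can be contracted during the induction.

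Let $U$ be a finite-dimensional real vector space with a symmetric bilinear form, and let $(C_\alpha)$ be a family in $U$ with $C_\alpha\cdot C_\beta\ge0$ for $\alpha\ne\beta$. A vector is \emph{nef} if it is nonnegative on every $C_\alpha$.

\begin{de}
Let $\nu$ be a convex Lipschitz function on a compact interval $I$. A convex function $\nu^*$ on $I$ is a \emph{competitor} of $\nu$ if it has the same values at both endpoints and lies above the two one-sided tangent lines of $\nu$ there.
\end{de}

A competitor of a competitor is a competitor. If $I$ is subdivided, competitors on the subintervals glue to a competitor on $I$. The competitors of $\nu$ form a convex set, which is compact in the uniform topology.

\begin{prop}\label{pl}
Let $\gamma>0$, $W\in U$, and $q(P)=2W\cdot P-\gamma P^2$. Let $E_1,\dots,E_s$ be members of $(C_\alpha)$ with distinct indices. Suppose that
\[
P(t)=P_0(t)-\sum_{i=1}^s\nu_i(t)E_i
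\]
is nef on a compact interval $I$, where $P_0$ is affine and the $\nu_i$ are convex and Lipschitz. Then there are competitors $\nu_i^*$ of the $\nu_i$, affine on each piece of a subdivision of $I$ into at most $6^s$ intervals, such that $P^*=P_0-\sum\nu_i^*E_i$ is nef and
\[
\int_Iq(P^*)\,dt\le\int_Iq(P)\,dt.
\]
\end{prop}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial.

\emph{Case 1: some $E_i$, say $E=E_1$, has $E^2<0$ and $W\cdot E\le0$.} Put
\begin{equation}\label{h}
h=\frac{P_0\cdot E}{E^2}+\sum_{i\ge2}\frac{E_i\cdot E}{|E^2|}\,\nu_i.
\end{equation}
This function is convex, and $P\cdot E=|E^2|(\nu_1-h)$, so $\nu_1\ge h$. Let $\ell$ be the maximum of the two endpoint tangent lines of $\nu_1$. Replace $\nu_1$ by its competitor $\tilde\nu=\max(\ell,h)\le\nu_1$. The new path $\tilde P=P+uE$, with $u=\nu_1-\tilde\nu\ge0$, is nef, and
\[
q(\tilde P)-q(P)=2u\,W\cdot E-\gamma u\,E\cdot(P+\tilde P)\le0.
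\]

On each of the at most two intervals where $\ell$ is affine, the set $\{h\le\ell\}$ is an interval. So $I$ splits into at most six intervals, on each of which $\tilde\nu$ is affine or equal to $h$. Where it is affine, we absorb $\tilde\nu E$ into $P_0$ and use induction.

Where $\tilde\nu=h$, we have $\tilde P=p(P_0)-\sum_{i\ge2}\nu_i\,p(E_i)$, with $p$ the orthogonal projection onto $E^\perp$. The projections of the $C_\alpha$ other than $E$ still meet nonnegatively, because
\[
p(C_\alpha)\cdot p(C_\beta)=C_\alpha\cdot C_\beta+\frac{(C_\alpha\cdot E)(C_\beta\cdot E)}{|E^2|}.
\]
They define the same notion of nefness on $E^\perp$. Induction in $E^\perp$, with $p(W)$ in place of $W$, gives $\nu_2^*,\dots,\nu_s^*$. Define $\nu_1^*$ by substituting these in \eqref{h}. The coefficients in \eqref{h} are nonnegative, so $\nu_1^*$ is a competitor of $h$. Gluing finishes this case.

\emph{Case 2: every $E_i$ has $E_i^2\ge0$ or $W\cdot E_i>0$.} Minimize $\int_Iq(P)\,dt$ over all tuples of competitors, \emph{without} requiring nefness. A minimizer exists by compactness, and we denote it again by $(\nu_i)$. Put $g_i=(\gamma P-W)\cdot E_i$. The first variation gives
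\begin{equation}\label{EL}
\int_Ig_i\,(\nu'-\nu_i)\,dt\ge0\qquad\text{for every competitor $\nu'$ of $\nu_i$.}
\end{equation}

Let $T_i$ be the set of interior points of $I$ near which $\nu_i$ is not affine, and let $I_i$ be its closed convex hull. For $t\in T_i$, replace $\nu_i$ by its chord on $[t-\epsilon,t+\epsilon]$. Then \eqref{EL} and continuity give $g_i(t)\ge0$. On any interval where $\nu_i$ is affine, $P\cdot E_i$ is concave, and so is $g_i$. It follows that $g_i\ge0$ on all of $I_i$.

Next take for $\nu'$ the maximum of the endpoint tangent lines of $\nu_i$. It equals $\nu_i$ outside $I_i$ and is strictly smaller in the interior of $I_i$. So \eqref{EL} gives
\begin{equation}\label{g0}
g_i=0\quad\text{in the interior of }I_i.
\end{equation}

We now check that $P$ is nef. It is nef at the endpoints of $I$. If $C_\alpha$ is not one of the $E_i$, or if $C_\alpha^2\ge0$, then $P\cdot C_\alpha$ is concave and hence nonnegative. For the remaining $E_i$ we have $W\cdot E_i>0$, so $\gamma P\cdot E_i=g_i+W\cdot E_i>0$ on $I_i$. On each component of $I\setminus I_i$, the function $P\cdot E_i$ is concave with nonnegative boundary values. Thus $P$ is nef.

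Subdivide $I$ at the endpoints of the $I_i$. This gives at most $2s+1\le6^s$ intervals. Let $\nu_i^*$ be the linear interpolation of $\nu_i$ on this subdivision. It is a competitor, and $P^*$ is nef. On a fixed piece, for each $i$, either $\nu_i$ is affine or $g_i=0$, by \eqref{g0}. So $Z=P-P^*$ is a combination of those $E_i$ with $g_i=0$, and $(\gamma P-W)\cdot Z=0$. For these $i$, the function $P\cdot E_i$ is constant on the piece, so $Z\cdot E_i=0$. Hence $Z^2=0$ and
\[
q(P^*)=q(P)+2(\gamma P-W)\cdot Z-\gamma Z^2=q(P).\qedhere
\]
\end{proof}

\section{Stability versus Uniform Stability for Surfaces}\label{smain}

\subsection{Normal surfaces}

\begin{thm}\label{main}
Let $(X,\Delta;L)$ be a polarized lc surface with $\sigma\le0$ and $\sigma<c$. Then either $\sigma=\sigma_C$ for a component $C$ of $\lfloor\Delta\rfloor$, or $M(N)=\sigma J(N)$ for a nontrivial chain $N$.
\end{thm}

\begin{proof}
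By Proposition \ref{curve}, we may assume that $\sigma<\sigma_C$ for all $C$. Let $N$ be the path on $(-\infty,b)$ given by Proposition \ref{one}, supported on $s$ curves. Its coefficients are bounded, since $L-N(t)$ is nef. Choose $t_*$ with $N(t_*)\ne0$.

For large $l$, subdivide $[-l,b-1/l]$ at $0$, at $t_*$, and at the times when a curve enters the support. There are at most $s+3$ pieces, and $G(N(t))$ is a constant divisor $G$ in the interior of each. On each piece apply Proposition \ref{pl}, with $U=N^1(Y)_\R$, the family of all integral curves, $W=H+G$, and the components of the support as the $E_i$. Competitors of nonnegative nondecreasing functions are nonnegative and nondecreasing. A smaller support can only decrease the term $2G\cdot P$ in \eqref{mu}. We thus obtain convex nondecreasing PL paths $N_l$ of admissible divisors, with at most $(s+3)6^s$ pieces, that agree with $N$ at $0$ and $t_*$ and satisfy
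\[
\int_{-l}^{b-1/l}\mu(N_l)\,dt\le\int_{-l}^{b-1/l}\mu(N)\,dt.
\]

A subsequence converges locally uniformly on $(-\infty,b)$ to a bounded convex path $N^*$ with finitely many affine pieces. It extends continuously to $b$, it is constant near $-\infty$, and $N^*(t_*)\ne0$.

On admissible divisors supported in a fixed finite set, $\mu$ is lower semicontinuous, because each term $A(E)E\cdot P$ is nonnegative. We have $\mu(N_l)\ge-C_2$ everywhere, and $\mu(N_l(t))\ge0$ for $t\le0$ by Lemma \ref{small}. Fatou's lemma gives
\[
\int_{-\infty}^b\mu(N^*)\,dt\le\int_{-\infty}^b\mu(N)\,dt\le0.
\]
Since $\mu(N^*)\ge\delta d(N^*)$ on $(-\infty,0]$, the constant value of $N^*$ near $-\infty$ is zero. After a translation of $t$, the path $N^*$ is therefore a nontrivial chain with $M(N^*)\le\sigma J(N^*)$. Equality holds by Proposition \ref{real}.
\end{proof}

\begin{cor}\label{crit}
A polarized lc surface with $c>0$ is uniformly K-stable if and only if it satisfies conditions {\rm(a)} and {\rm(b)} of Corollary \ref{B}.
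\end{cor}

\begin{proof}
If $\sigma>0$, both conditions follow from Propositions \ref{real} and \ref{curve}. If $\sigma\le0$, then $\sigma<c$, and Theorem \ref{main} shows that one of them fails.
\end{proof}

\begin{cor}\label{csck}
Let $(X,L)$ be a smooth polarized surface with $K_X\cdot L>0$ such that $\operatorname{Aut}^\circ(X,L)$ consists of scalars. Then exactly one of the following holds: $c_1(L)$ contains a cscK metric, or there is a nontrivial chain $N$ with $M(N)\le0$.
\end{cor}

\begin{proof}
Combine Fact \ref{ytd} with Corollary \ref{crit} for $\Delta=0$.
\end{proof}

\begin{ex}\label{hex}
Condition (b) does not follow from (a). In the lc pairs of \cite[\S7]{Hat}, the surface $X$ is smooth, $H$ is ample, and $H'=cL-H$ is nef and orthogonal to a component $C_0$ of $\lfloor\Delta\rfloor$. Thus $\sigma_{C_0}=0$.

Hattori's Hodge index argument also gives (a). The classes $H+H'$ and $H-H'$ are orthogonal, with squares $c^2V$ and $4H^2-c^2V\in(-c^2V,0)$. Let $N$ be admissible, let $N_X$ be its trace on $X$, and put $P_X=L-N_X$, $x=H\cdot P_X$ and $y=H'\cdot P_X$. Then $0\le x,y\le cV/2$, and
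\[
c^2V\,P_X^2\le(x+y)^2-(x-y)^2=4xy,
\]
with strict inequality if $x\ne y$. Hence $m(N)\ge2x-cP_X^2\ge0$, and the last inequality is strict unless $P_X\equiv0$ or $N_X=0$. If $N_X=0$, then $m(N)\ge c\,d(N)$. It follows that $M>0$ on every nontrivial chain.
\end{ex}

\subsection{Semi-log canonical surfaces}

Let $(X,\Delta;L)$ be a polarized semi-log canonical (slc) surface. Let $(X_i,\Delta_i;L_i)$ be the components of its normalization, where $\Delta_i$ includes the conductor, and let $V_i$ and $c_i$ be their invariants. We use two results of \cite[\S6.2]{Hat}. If some $c_i$ differs from $c$, the pair is K-unstable. If all $c_i$ equal $c$, then $VM^\NA$ and $VJ^\NA$ of a test configuration are the sums of $V_iM^\NA$ and $V_iJ^\NA$ over the components of its normalization.

\begin{cor}\label{slc}
A polarized slc surface with $c>0$ is uniformly K-stable if and only if every $(X_i,\Delta_i;L_i)$ has $c_i=c$ and satisfies {\rm(a)} and {\rm(b)}.
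\end{cor}

\begin{proof}
Sufficiency follows from Corollary \ref{crit} and the sum formulas. Conversely, suppose that $M^\NA\ge\epsilon J^\NA$ on $X$ with $\epsilon>0$. Then $c_i=c$ for all $i$, and it remains to show that each $X_i$ is uniformly K-stable.

Take a chain on $X_i$ of the second kind in Proposition \ref{real}. Let $\overline{\mathcal A}$ be the section ring of its test configuration together with the trivial ones on the other components. The coefficients of $\tau^{-\lambda}$ with $\lambda>0$ vanish along the conductor, so they descend to $X$. Let $\mathcal A\subset\overline{\mathcal A}$ be the subring of elements whose coefficients all descend. The section ring of the normalization is finite over that of $X$, so $\overline{\mathcal A}$ is finite over $\mathcal A$. Hence $\mathcal A$ is finitely generated, and it defines a test configuration of $X$ with the given normalization. The sum formulas and Proposition \ref{real} show that the threshold of $X_i$ is at least $\epsilon$.
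\end{proof}

\subsection{Algebraicity of the stability threshold}

\begin{thm}\label{alg}
Under the assumptions of Theorem \ref{main}, $\sigma$ is an algebraic number.
\end{thm}

\begin{proof}
The $\sigma_C$ are rational. So we may assume that $\sigma<0$ and that it is attained by a chain $N$ on $[0,1]$. Put $P=P(1)$. We first show that the nef cone of $Y$ is rational polyhedral near $P$.

If $P$ is big, write it as the sum of an ample class and an effective divisor. A nearby class is nef exactly when it is nonnegative on the finitely many components of that divisor.

Suppose that $P^2=0$. Every truncation of $N$ has $\int\mu\,dt\ge0$, and the full integral is zero. Hence $\mu(N(1))\le0$. By \eqref{exc} and \eqref{mu},
\[
K_Y\cdot P\le\bigl(H+G(N(1))\bigr)\cdot P\le\sigma V/2<0.
\]
Decomposing $P$ by the cone theorem, we find a $K_Y$-negative extremal curve orthogonal to $P$. It is either a $(-1)$-curve or a fibre of a ruling. Contracting the $(-1)$-curves in turn, we see that $P$ is proportional to the fibre $F$ of a fibration of $Y$ in rational curves.

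The classes that are nonnegative on all components of fibres form a rational polyhedral cone containing $\pm F$. For each class $x$ in it, $x+lF$ is nef for large $l$. Indeed, if $x\cdot F=0$, then $x$ is a multiple of $F$. If $x\cdot F>0$, then $x+lF$ is big for some $l$. It is then negative on only finitely many curves, all horizontal, and we increase $l$. Applying this to a finite set of generators shows that this cone agrees with the nef cone near $F$.

Now fix the curves $E_i$ in the support of $N$, the number of nodes $t_j$, and the set of pairs $(i,j)$ with $\nu_{E_i}(t_j)=0$. Consider the chains with these data whose endpoint lies in a small rational polyhedral neighbourhood of $P$ in the nef cone. Given the endpoint condition, nefness only has to be checked on the $E_i$ at the nodes, since the degree on any other curve is nonincreasing in $t$. These chains therefore form a semialgebraic set defined over $\Q$, in the variables $t_j$ and $\nu_{E_i}(t_j)$. On this set $M$ and $J$ are polynomials with rational coefficients, and $\sigma$ is the minimum of $M/J$. By the Tarski--Seidenberg theorem, $\sigma$ is algebraic.
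\end{proof}

\end{document}
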